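\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Rapid phase ordering on $\Z^d$ without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Glauber dynamics for the low-temperature $q$-state Potts model on $(\Z/n\Z)^d$, for all $d\ge2$ and $q\ge2$. Started from a monochromatic configuration, or from independent spins with a sufficient bias toward one color, the dynamics reaches the corresponding phase in total variation after $n^{d+o(1)}$ updates. The required bias does not depend on the temperature. We also prove phase ordering for all small, finite-range, color-symmetric perturbations of the model, including Ising models with interactions of either sign. The proof has two parts. First, we show that a contour of size $K$ can be removed at a cost subexponential in $K$, which gives a weak Poincar\'e inequality within a phase. Second, we lift this inequality to initializations far from equilibrium by a multiscale expansion, which replaces the monotone couplings used in earlier work on the lattice.
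\end{abstract}

\section{Introduction}

A spin system with several phases has exponentially slow Glauber dynamics, because the chain rarely passes from one phase to another. One still expects that a chain started with a bias toward one phase quickly equilibrates within it. This is the phase ordering problem of statistical physics~\cite{Bray}; a version of it appears as \cite[Chapter IV, Open Problem 7]{Liggett}. It is also the basic question behind the use of local Markov chains to sample multimodal distributions.

Rigorous results are known for the Curie--Weiss model~\cite{LLP}, for trees~\cite{CM}, and for random regular graphs~\cite{GSi,GSS,LS,GaSt}. On the lattice, Gheissari and Sinclair~\cite{GSi} treated the Ising model from the all-plus configuration, obtaining near-linear running time for $d=2$ and quasi-polynomial running time for $d\ge3$. Gheissari and Sly~\cite{GSl} proved phase ordering on $\Z^2$ from sufficiently biased product measures, extending a zero-temperature theorem of Fontes, Schonmann and Sidoravicius~\cite{FSS}. For $d\ge3$ their result is conditional on a quasi-polynomial mixing bound with plus boundary conditions. In the plane, polynomial mixing with plus boundary conditions was recently obtained by Ganguly and Gheissari~\cite{GG}.

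The lattice phase ordering results all concern the ferromagnetic Ising model, and they trap the dynamics between ordered copies of itself. Paliy and Sohn~\cite{PS} took up the question of phase ordering when no such order exists. They answered it for $\Z_2$ synchronization at large signal strength, using a drift of the magnetization toward the phase. On $\Z^d$ there is no such drift, since a flat interface has no reason to move. The standard non-monotone lattice model is the Potts model with $q\ge3$. Its low-temperature phases can be sampled by algorithms built on contours~\cite{HPR,BCHPT}. To our knowledge, however, it was not known in any dimension $d\ge2$ whether its Glauber dynamics reaches a phase in polynomial time, even from a monochromatic start.

Let $\T=(\Z/n\Z)^d$. For $\sigma:\T\to\Z_q$, let $H_0(\sigma)$ be the number of edges whose endpoints have different colors. The Potts measure is $\mu(\sigma)\propto e^{-\beta H_0(\sigma)}$. Let $\mu^0$ be $\mu$ conditioned on color $0$ being strictly more frequent than each other color. In the Glauber dynamics $(X_t)_{t\ge0}$, each site carries a rate-one clock and resamples its color from the conditional law when the clock rings. One unit of time is thus about $n^d$ updates. We call $X_0$ \emph{$\eps$-biased} if its coordinates are independent and $\P(X_0(x)\ne0)\le\eps$ for every $x$. This includes $X_0\equiv0$.

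\begin{theorem}\label{thm:potts}
For all $d,q\ge2$ there are $\eps_0,\beta_0,c>0$ such that the following holds for every $\beta\ge\beta_0$, every $A>0$, and all $n\ge n_0(\beta,A)$. If $X_0$ is $\eps_0$-biased, then
\begin{equation}\label{eq:main}
\E\big\|\P_{X_0}(X_t\in\cdot\,)-\mu^0\big\|_{\TV}\le n^{-A}
\qquad\text{for all}\qquad e^{(\log n)^{1-1/(4d)}}\le t\le e^{cn},
\end{equation}
where the expectation is over $X_0$. Consequently, if $\xi\in\Z_q$ is uniform and independent, then the law of $X_t+\xi$ is within $2n^{-A}$ of $\mu$ at these times.
\end{theorem}

As in~\cite{GSl}, $\eps_0$ is fixed before $\beta$, so the initialization may be far more disordered than equilibrium. The theorem does not cover all subcritical temperatures or arbitrarily weak biases, and we do not expect its time bound to be optimal.

\subsection{Interactions of either sign}

The argument is stable under perturbation. Let $V$ be a function of the spins in $[-R,R]^d$ that vanishes on constant configurations and is unchanged when a constant is added to all spins. With $\theta_x$ denoting translation, put
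\[
H(\sigma):=H_0(\sigma)+\sum_{x\in\T}V(\theta_x\sigma),\qquad \delta:=\|V\|_\infty,
\]
and define $\mu$, $\mu^0$ and the dynamics using $H$. For $q=2$, this class contains the Ising model with weak additional finite-range couplings of arbitrary signs.

\begin{theorem}\label{thm:perturbed}
For all $d,q\ge2$ and $R\ge1$ there are $\delta_0,\beta_0,c>0$ such that, if $\delta\le\delta_0$ and $\beta\ge\beta_0$, the conclusions of Theorem~\ref{thm:potts} hold for $H$ and every $e^{-\beta/4}$-biased initialization.
\end{theorem}

Let $\mu^0_\infty$ be the Gibbs measure on $\Z^d$ obtained from boundary condition $0$.

\begin{corollary}\label{cor:infinite}
In the setting of either theorem, run the dynamics on $\Z^d$. For every $A>0$ and all large $t$, the expected total variation distance between $\P_{X_0}(X_t\in\cdot\,)$ and $\mu^0_\infty$, both restricted to $[-t,t]^d$, is at most $t^{-A}$.
\end{corollary}

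Throughout, $C$ and $c$ are positive constants depending only on $d,q,R$. We take $\beta$ large and $\delta$ small in terms of these, and we set $\alpha:=1/(3d)$.

\subsection{A weak Poincar\'e inequality within a phase}

Passing to gradients identifies the $q$ phases. Write $\nabla\sigma(x):=(\sigma(x+e_i)-\sigma(x))_{i\le d}$, viewed as values on the edges leaving $x$. Let $\Omega$ be the set of all $\omega:\T\to\Z_q^d$ whose edge values sum to zero around every unit square. It contains the gradients, together with configurations that wind around the torus. The energy is a sum of local functions of $\nabla\sigma$, so it extends to $\Omega$. Let $\pi\propto e^{-\beta H}$ on $\Omega$.

An update at $x$ resamples $\omega$ among the configurations $\omega+b\nabla\one_x$, $b\in\Z_q$. Denote the corresponding conditional expectation and variance by $E_x$ and $\Var_x$, and set
\[
\cE_B(f):=\sum_{x\in B}\pi[\Var_xf],\qquad \cE:=\cE_\T .
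\]
The process $\nabla X_t$ is this $\pi$-reversible chain.

\begin{theorem}\label{thm:WP}
Let $K\ge2$ and $n\ge CK^2$. If $f:\Omega\to\mathbb R$ depends only on the sites in $S$, then
\[
\Var_\pi(f)\le T(K)\,\cE(f)+C|S|e^{-\beta K/4}\|f\|_\infty^2,
\qquad
\log T(K):=C\big(K^{1-\alpha}+\beta\min\{\delta K,K^{1-\alpha}\}\big).
\]
\end{theorem}

Inequalities of this form are due to R\"ockner and Wang~\cite{RW}. They were used for sampling in~\cite{HMRW}, and within a phase by Galanis and \v Stefankovi\v c~\cite{GaSt}. What matters here is that $\log T(K)$ is sublinear in $K$. Sweeping a hyperplane through a droplet gives only a bound linear in its surface, which is too weak for our purpose.

\subsection{Lifting to initializations far from equilibrium}

Theorem~\ref{thm:WP} controls starts whose density with respect to $\pi$ is at most $e^{c\beta K}$. Our initializations have density exponential in the volume. For monotone chains this gap can be closed by comparison with an annealed chain, as in~\cite{GaSt}. We close it by expanding the initial density in local perturbations of $\pi$.

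We treat the two theorems together. Let $\lambda$ be a large constant in the setting of Theorem~\ref{thm:potts}, and let $\lambda=\beta/5$ in that of Theorem~\ref{thm:perturbed}. In both cases $\lambda\le\beta/5$. For a large constant $C_1$, define
\[
t(k):=\lambda\exp\Big(C_1\big(k^{1-\alpha}+\beta\min\{\delta k,k^{1-\alpha}\}\big)\Big),
\qquad k_j:=2^j,\quad t_0:=0,\quad t_j:=t(k_j)\ \ (j\ge1).
\]

\begin{theorem}\label{thm:lift}
Let $X_0$ be $e^{-5\lambda/4}$-biased, let $J\ge0$, and suppose $n\ge Ck_J^2$. Then, for all $t\ge t_J$,
\[
\E\big\|\P_{X_0}(\nabla X_t\in\cdot\,)-\pi\big\|_{\TV}\le\exp\big(n^de^{-\lambda k_J/2}\big)-1 .
\]
\end{theorem}

The proof groups the perturbations into a hierarchy of clusters, in the spirit of~\cite{Gacs,FSS,GSl}. It needs no order on configurations and no control of where a large droplet moves.

\section{Proof overview}

This section collects the equilibrium facts that we use. It then reduces Theorem~\ref{thm:WP} to a local estimate, proved in Section~\ref{sec:remove}, and deduces the main results from Theorem~\ref{thm:lift}. That theorem is proved in Sections~\ref{sec:heal} and~\ref{sec:lift}.

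\subsection{Contours}

Distances are in the sup norm, and $N(Z,r)$ is the $r$-neighborhood of $Z$. Put $\rho:=4R+4$, with $R=1$ if $V=0$. For $\omega\in\Omega$, let $\supp\omega:=\{x:\omega(x)\ne0\}$, and let the \emph{size} $|\omega|$ be the number of nonzero edge values. Then $|H(\omega)-|\omega||\le C\delta|\omega|$.

A \emph{contour} is a nonzero $\gamma\in\Omega$ whose support is connected by steps of length at most $\rho$. Two contours are \emph{compatible} if their supports are more than $\rho$ apart. Every $\omega$ is a unique sum of compatible contours, and we write $\gamma\in\omega$ for its summands. The energy is additive over them. Hence $\pi$ is a gas of compatible contours with weights
\[
w(\gamma):=e^{-\beta H(\gamma)}\le e^{-\beta|\gamma|/2}.
\]
At most $C^k$ contours of size $k$ contain a given site. If $\omega$ is supported in a cube of side less than $n/2$, then $\omega=\nabla\varphi$ for a unique $\varphi$ supported within distance $1$ of that cube. We call $\varphi$ its \emph{potential}.

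For a set $\cP$ of contours, let $\pi_\cP$ be the gas restricted to $\cP$ and let $Z_\cP$ be its partition function.

\begin{lemma}\label{lem:gas}
The following hold for every $\cP$.
\begin{enumerate}
\item[(a)] A family $\Gamma$ is present with probability at most $w(\Gamma):=\prod_{\gamma\in\Gamma}w(\gamma)$.
\item[(b)] $\Var_{\pi_\cP}(f)\le2\,\pi_\cP\big[\sum_{\gamma\in\omega}(f(\omega)-f(\omega-\gamma))^2\big]$.
\item[(c)] $\log Z_\cP=\sum_{\mathcal X}\mathfrak a(\mathcal X)$, summed over clusters of contours in $\cP$, with translation-invariant weights that do not depend on $\cP$. The sum of $|\mathfrak a(\mathcal X)|$ over clusters of diameter at least $r$ that come within distance $\rho$ of a given site is at most $e^{-r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by deleting $\Gamma$, and (c) is the cluster expansion of Koteck\'y and Preiss~\cite{KP}. For (b), follow~\cite{FFG,CGGPSV}: let each contour die at rate $1$ and, when compatible, be born at rate $w(\gamma)$. The expectation in (b) is the Dirichlet form of this chain. The sum of $|\gamma'|w(\gamma')$ over $\gamma'$ incompatible with $\gamma$ is at most $|\gamma|/2$. By path coupling, the distance $\sum_{\gamma\in\omega\triangle\omega'}|\gamma|$ contracts at rate $1/2$, so the spectral gap is at least $1/2$.
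\end{proof}

A \emph{chain} is a sequence of clock rings at increasing times, with consecutive sites within distance $\rho$. Its \emph{displacement} is the distance between its first and last sites. Information travels only along chains, and counting them gives, for $L\ge C(1+t)$,
\begin{equation}\label{eq:speed}
\P\big(\text{a chain from a given site has displacement at least $L$ by time $t$}\big)\le e^{-L}.
\end{equation}
Put $L_0:=10\rho$ and $L_j:=\lceil C_2t_j\rceil$ for $j\ge1$, with $C_2$ large. We choose $C_1$ and $C_2$ first, then $\delta_0$ and the constant value of $\lambda$, and finally $\beta_0$. Since $\sum_j\min\{\delta,2^{-\alpha j}\}\le C\sqrt\delta$, these choices ensure that
\begin{equation}\label{eq:summable}
\sum_{j\ge1}\frac{1+\log\big(k_{j-1}(2L_j+1)^d\big)}{k_{j-1}}\le C\big(1+\log\lambda+\beta\sqrt\delta\big)\le\frac\lambda4 .
\end{equation}
This is where the sublinear growth of $\log T(K)$ is needed.

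\subsection{Proof of the weak Poincar\'e inequality}

Write $\cD(\gamma):=\pi\big[\one_{\gamma\in\omega}(f(\omega)-f(\omega-\gamma))^2\big]$.

\begin{proposition}\label{prop:local}
Let $K\ge2$, $n\ge CK^2$ and $x\in\T$. There is a cube $B$ of radius $O(K^2)$ centered at $x$ such that, for all $f$,
\[
\sum_{\gamma:\,x\in\supp\gamma}\cD(\gamma)\le T(K)\,\cE_B(f)+Ce^{-\beta K/4}\|f\|_\infty^2 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:WP}]
By Lemma~\ref{lem:gas}(b), $\Var_\pi(f)\le2\sum_\gamma\cD(\gamma)$, and $\cD(\gamma)=0$ unless $\gamma$ meets $S$. Sum Proposition~\ref{prop:local} over $x\in S$. Each site lies in $O(K^{2d})$ of the cubes, and this factor is absorbed into $T(K)$.
\end{proof}

\subsection{Phase ordering and sampling}

\begin{proof}[Proof of Theorems~\ref{thm:potts} and~\ref{thm:perturbed}]
Set $\eps_0:=e^{-5\lambda/4}$. Call a configuration \emph{tame} if all its contours have diameter less than $n/10$. A tame $\sigma$ equals $b+\sum_\gamma\varphi_\gamma$ for a unique $b\in\Z_q$, its \emph{external color}, where the $\varphi_\gamma$ are the potentials of its contours. A single spin change between tame configurations preserves $b$, because it alters the sum only within distance $n/4$ of the site.

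By Lemma~\ref{lem:gas}(a), $\pi(\text{not tame})\le e^{-cn}$. Put $v_\gamma:=|\supp\varphi_\gamma|$, which is at most $\min\{n|\gamma|,C|\gamma|^d\}$, and put $z:=\beta/(4n)$. Summing over contours of diameter less than $n/10$, the same lemma gives
\[
\pi\big[e^{z\sum_{\gamma\in\omega}v_\gamma}\big]\le\exp\Big(\sum_\gamma w(\gamma)(e^{zv_\gamma}-1)\Big)\le e^{zn^d/4}.
\]
So the external color occupies more than half of the torus, except with probability $e^{-cn}$. Let $\bar\mu$ be $\mu$ conditioned on being tame with external color $0$. Its gradient has law $\pi(\,\cdot\mid\text{tame})$, and $\|\bar\mu-\mu^0\|_{\TV}\le e^{-cn}$.

Let $J$ be the least integer with $n^de^{-\lambda k_J/2}\le n^{-A}/4$. Then $k_J=O(\log n)$, so $t_J\le\exp((\log n)^{1-1/(4d)})$ and $L_J=n^{o(1)}$ for large $n$. By Theorem~\ref{thm:lift}, the law of $\nabla X_{t_J}$ is within $n^{-A}/2$ of $\pi$ in expectation. It remains to identify the external color.

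Fix $j<J$ and $t\in[t_j,t_{j+1}]$, and put $L:=L_{j+1}$. Tile $\T$ by boxes with sides between $L$ and $2L$. Call a box \emph{bad} if one of the following occurs in its $10L$-neighborhood:
\begin{itemize}
\item a chain has displacement at least $L$ by time $t$;
\item the dynamics restricted to this neighborhood has, at time $t$, a contour joining the box to distance $L$.
\end{itemize}
If such a contour is present in $X_t$, then the box is bad. To bound the probability of a bad box, embed the neighborhood in a torus of side $30L$ and apply Theorem~\ref{thm:lift} there at level $j$. With \eqref{eq:speed} and \eqref{eq:summable}, this gives the bound $CL^d(e^{-\lambda k_j/2}+e^{-cL})\le Ce^{-\lambda/4}$.

Badness has a bounded range of dependence, measured in boxes. If $X_t$ is not tame, there is a path of $cn/L$ bad boxes. Counting paths, this has probability at most $e^{-\sqrt n}$. Every state visited by time $t_J$ is either $X_{t_J}$ or the state just before a ring. Hence $X_t$ is tame for all $t\le t_J$, except with probability $(1+n^dt_J)e^{-\sqrt n}$.

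The nonzero sites of $X_0$ form a subcritical percolation. So, except with probability $e^{-cn}$, adding them one at a time to the zero configuration passes only through tame configurations. Thus $X_0$, and therefore $X_{t_J}$, has external color $0$ outside an event of superpolynomially small probability. It follows that the law of $X_{t_J}$ is within $2n^{-A}/3$ of $\bar\mu$ in expectation.

Finally, $\bar\mu\le2q\mu$, and the chain leaves the support of $\bar\mu$ only through a configuration that is not tame. Started from $\bar\mu$, it therefore agrees with the stationary reflected chain up to time $t$, except with probability $Cn^d(1+t)e^{-cn}$. This proves \eqref{eq:main} after decreasing $c$. The statement about $X_t+\xi$ follows from the $\Z_q$ symmetry of $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
Take $n=\lceil t^2\rceil$. By \eqref{eq:speed}, the dynamics on $\Z^d$ and on $\T$ can be coupled to agree on $[-t,t]^d$ at time $t$, except with probability $e^{-ct}$. Under $\bar\mu$ and $\mu_\infty^0$, the spins there are determined by the contours whose potentials meet $[-t,t]^d$. By Lemma~\ref{lem:gas}(a) and (c), the two laws of these contours are within $e^{-ct}$. Now apply \eqref{eq:main}.
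\end{proof}

\section{Removing large contours}\label{sec:remove}

This section proves Proposition~\ref{prop:local} by canonical paths~\cite{JS}. The difficulty is entropy. A path that forgets the fine structure of a contour's surface loses a factor exponential in its size. We therefore shrink contours by deleting a thin slab and translating the rest, which keeps almost all of that structure.

Put $m:=\lceil K^{1-1/(2d)}\rceil$. Call a contour \emph{small} if its size is at most $s$, and \emph{large} otherwise. With $K_0$ a large constant, we prove the proposition in two cases, with $T(K)$ replaced by $T'$:
\[
\begin{array}{llll}
\text{Case A:}& s=0,& K\le e^{\beta/(20d)},& T'=K^Ce^{C\delta\beta K};\\[2pt]
\text{Case B:}& s=m,& K\ge K_0,& T'=e^{C\beta m\log K}.
\end{array}
\]
This suffices. Indeed, for $K>e^{\beta/(20d)}$ we have $\beta m\log K\le CK^{1-\alpha}$. For smaller $K$ we use the better of the available bounds.

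\subsection{Reduction to a cube}

Let $D:=10\rho K$. For $1\le j\le K+1$, let $\Lambda_j$ be the cube of radius $3jD$ about $x$. Consider the disjoint shells $\{y:|\dist(y,x)-3jD|\le D\}$, and let $B$ be the cube of radius $3(K+2)D$. Let $A_j$ be the event that no large contour meets the $j$th shell and that the large contours contained in $\Lambda_j$ have total size at most $K$.

Some $A_j$ occurs if the large contours meeting $B$ have total size at most $K$. By Lemma~\ref{lem:gas}(a), this fails with probability at most
\[
e^{-\beta K/4}\exp\Big(\sum_{\gamma\text{ large, meeting }B}e^{-\beta|\gamma|/4}\Big)\le2e^{-\beta K/4}
\]
in both cases. Call a contour \emph{inner} if it is contained in $\Lambda_j$, and \emph{outer} otherwise. Let $f_j$ be any function of the outer contours. On $A_j$, a contour through $x$ is inner, and deleting it preserves $A_j$ and $f_j$. The weights of the contours through $x$ sum to at most $1$, so
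\[
\sum_{\gamma:\,x\in\supp\gamma}\cD(\gamma)\le8e^{-\beta K/4}\|f\|_\infty^2+4\sum_j\pi\big[\one_{A_j}(f-f_j)^2\big].
\]
It remains to choose $f_j$ so that
\begin{equation}\label{eq:goal}
\pi\big[\one_{A_j}(f-f_j)^2\big]\le T'\cE_B(f).
\end{equation}

Fix $j$, condition on outer contours consistent with $A_j$, and omit them from the notation. Let $Q$ be the cube of radius $3jD-D+1$. The outer contours and the complement of $\Lambda_j$ are at distance at least $8\rho K$ from $Q$. For a configuration $\Psi$ whose potential is supported in $Q$, consider the event that all contours of $\Psi$ are present and all other inner contours are small. Let $W(\Psi)$ be its conditional probability, let $\nu_\Psi$ be the law given this event, and put
\[
F(\Psi):=\nu_\Psi[f],\qquad f_j:=F(0).
\]
The event $A_j$ is the disjoint union of these events over $\Phi\in\mathfrak F$, a set of configurations of size at most $K$. We enlarge $\mathfrak F$ to contain all such $\Phi$ with potential in $Q$ and only large contours.

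We compare single spin changes with $\cE$ as follows. If $\omega'=\omega+b\nabla\one_z$, and $[\omega]_z$ denotes the set of all $q$ such configurations, then
\begin{equation}\label{eq:flip}
\min\{\pi(\omega),\pi(\omega')\}\,(f(\omega)-f(\omega'))^2\le2\pi([\omega]_z)\Var_zf(\omega).
\end{equation}

\subsection{Lexicographic erasure}

\begin{lemma}\label{lem:lex}
Let $\varphi:\Z^d\to\Z_q$ have finite support, let $U$ be the set of sites lexicographically larger than $z$, and let $\psi:=\varphi\one_{U^c}$. Let $k$ be the number of nonzero edges of $\nabla\varphi$ in direction $e_d$ with an endpoint in $U$. Then $|\nabla\varphi|-|\nabla\psi|\ge(k-1)_+$. Moreover, $\varphi$ is determined by $\psi$, $z$, and these $k$ edges with their values.
\end{lemma}

\begin{proof}
The set $U$ meets each axis-parallel line in a ray, in the whole line, or not at all. Setting $\varphi$ to zero there does not increase the number of changes along the line. In direction $e_d$, only one line is partly in $U$. All $k$ edges disappear, and at most one is created. The values on $U$ are recovered by summing the edge values from infinity.
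\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} in Case A]
There are no small contours, so $F=f$ and $W\propto e^{-\beta H}$. Erase the potential of $\Phi$ one site at a time, in decreasing lexicographic order. Let $\Psi$ be the state just before $z$ is erased. By Lemma~\ref{lem:lex}, the total weight of the $\Phi\in\mathfrak F$ that lead to $\Psi$ is at most
\[
W(\Psi)\,e^{C\delta\beta K}\sum_{k\ge0}(Cq|Q|)^ke^{-\beta(k-1)_+}\le K^Ce^{C\delta\beta K}W(\Psi).
\]
The next state $\Psi'$ has $|\Psi'|\le|\Psi|$ by the same lemma, so $W(\Psi)\le e^{C\delta\beta K}W(\Psi')$. Apply Cauchy--Schwarz along the path, which has at most $|Q|$ steps, and then \eqref{eq:flip}. Averaging over the outer contours gives \eqref{eq:goal}.
\end{proof}

From now on we are in Case B. Define
\[
\mathfrak g(\omega):=\sum_{\gamma\in\omega\text{ small, inner}}(f(\omega)-f(\omega-\gamma))^2+\sum_{z\in Q}\sum_{b\in\Z_q}(f(\omega)-f(\omega+b\nabla\one_z))^2 .
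\]
Erase a small contour $\gamma$ lexicographically while keeping the rest of $\omega$ fixed. This takes at most $Cm^d$ spin changes and raises the energy by at most $Cm$. For given $\gamma$ and step, the map from $\omega$ to the current state is injective. There are at most $|B|C^m$ choices of $\gamma$, so \eqref{eq:flip} gives
\begin{equation}\label{eq:g}
\pi[\mathfrak g]\le e^{C\beta m}\cE_B(f).
\end{equation}

\begin{lemma}\label{lem:step}
We have $\Var_{\nu_\Psi}(f)\le2\nu_\Psi[\mathfrak g]$. If $\Psi'$ is obtained from $\Psi$ by one spin change in $Q$, or by removing a small contour, then
\[
(F(\Psi)-F(\Psi'))^2\le Ce^{m}\big(\nu_\Psi[\mathfrak g]+\nu_{\Psi'}[\mathfrak g]\big).
\]
\end{lemma}

\begin{proof}
Under $\nu_\Psi$, the remainder $\omega-\Psi$ is a gas of small contours, so the first claim is Lemma~\ref{lem:gas}(b). Conditioning on an event of probability $p$ changes a mean by at most $(\Var/p)^{1/2}$.

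For a spin change at $z$, condition both remainders on having no contour within distance $2\rho$ of $z$. Here $p\ge1/2$, and the two remainders then have the same law. If $\Psi'=\Psi-\gamma$, condition the remainder under $\nu_{\Psi'}$ on being compatible with $\gamma$. Here $p\ge e^{-m}$ by Lemma~\ref{lem:gas}(c), and the result is the law of the remainder under $\nu_\Psi$. In both cases, for a common remainder, the squared difference of the two values of $f$ is a term of $\mathfrak g$.
\end{proof}

\subsection{Deleting layers}

We regard configurations in $Q$ as living in $\Z^d$. The small contours give them an effective energy that is almost local and translation invariant.

\begin{lemma}\label{lem:effective}
Let $\delta':=C(\delta+1/\beta)$. There is a function $u$ with $|u|\le\delta'$ such that, for $|\Psi|\le2K$,
\[
-\log W(\Psi)=\mathrm{const}+\beta\Big(|\Psi|+\sum_{y\in\supp\Psi}u(\theta_y\Psi)\Big)+O(1).
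\]
Moreover, $|u(\Psi)-u(\Psi')|\le\delta'e^{-r}$ if $\Psi$ and $\Psi'$ agree within distance $r$ of the origin.
\end{lemma}

\begin{proof}
Up to a constant factor, $W(\Psi)$ is $e^{-\beta H(\Psi)}$ times the partition function of the allowed small contours compatible with $\Psi$. By Lemma~\ref{lem:gas}(c), the logarithm of the latter is a constant minus the sum of $\mathfrak a(\mathcal X)$ over clusters incompatible with $\Psi$. We may sum over all clusters of small contours in $\Z^d$, at a cost of $|\Psi|e^{-K}\le1$. Assign each cluster to the lexicographically first site of $\supp\Psi$ within distance $\rho$ of it. Assign each nonzero term $V(\theta_z\cdot)$ to the first site of $\supp\Psi$ on which it depends. The bounds on $u$ follow from Lemma~\ref{lem:gas}(c).
\end{proof}

For a set of sites $\Sigma$, put
\[
M(\Psi,\Sigma):=\sum_{y\in\supp\Psi}e^{-\dist(y,\Sigma)}.
\]
Suppose that $\Psi'$ is obtained from $\Psi$ by \emph{surgery along $\Sigma$}. By this we mean that, apart from $CM(\Psi,\Sigma)$ sites on each side, the two supports are in bijection, and a site at distance $r$ from $\Sigma$ has the same $(r-3)$-neighborhood as its image, up to translation. Lemma~\ref{lem:effective} then gives
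\begin{equation}\label{eq:surgery}
\Big|\log\frac{W(\Psi)}{W(\Psi')}+\beta\big(|\Psi|-|\Psi'|\big)\Big|\le C\beta\delta'M(\Psi,\Sigma)+C.
\end{equation}

A \emph{layer} in direction $i$ is a hyperplane $\{y_i=t\}$. Let $I$ be an interval of layers in one direction. Define $\Phi_I$ by deleting these layers from the potential of $\Phi$ and shifting all higher layers down to close the gap. The new potential is still supported in $Q$, and the operation is a surgery along $I$. Put $G(I):=|\Phi|-|\Phi_I|$. All nonzero edges lying within the layers of $I$ disappear. On each line perpendicular to them, the nonzero edges with an endpoint in $I$ are replaced by at most one. In particular, $G(I)\ge0$.

\begin{lemma}\label{lem:slab}
For every nonzero $\Phi\in\mathfrak F$ there are a direction and an interval $I$ of layers meeting $Q$ such that at most $2m$ nonzero edges have an endpoint in $I$, and
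\[
G(I)\ge c\big(M(\Phi,I)+\sqrt K\big).
\]
\end{lemma}

\begin{proof}
Call a layer \emph{heavy} if more than $m$ nonzero edges have an endpoint in it, and \emph{light} otherwise. Each direction has at most $2K/m$ heavy layers. Greedily partition the light layers meeting $Q$ into at most $CK/m$ intervals, each touched by at most $2m$ nonzero edges. We sum over all intervals in all directions.

Consider a nonzero edge in direction $j$. If it lies within a light layer of some direction $i\ne j$, it contributes to the corresponding $G(I)$. Otherwise it lies on one of at most $(2K/m)^{d-1}$ lines in direction $j$. On each such line, all but $CK/m$ nonzero edges are accounted for by the gains in direction $j$: we lose one edge per interval, and the edges with both endpoints in heavy layers. Since $|\Phi|>m\ge K^{3/4}$,
\[
\sum_IG(I)\ge|\Phi|-C(K/m)^d\ge|\Phi|-C\sqrt K\ge|\Phi|/2 .
\]
On the other hand, $\sum_IM(\Phi,I)\le C|\Phi|$ and $\sum_I\sqrt K\le CK^{3/2}/m\le C|\Phi|$. The claim follows by averaging.
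\end{proof}

Fix such an interval for each $\Phi$. Then $M(\Phi,I)\le CG(I)\le Cm$. For $\delta'$ small and $K_0$ large, \eqref{eq:surgery} gives
\begin{equation}\label{eq:gain}
W(\Phi)\le e^{-\beta G(I)/2}W(\Phi_I).
\end{equation}
Let $\Phi^\flat\in\mathfrak F$ be obtained from $\Phi_I$ by removing all its small contours. Directly from the definition of $W$, removing a family $\Delta$ of contours from $\Psi$ satisfies
\begin{equation}\label{eq:drop}
W(\Psi)\le w(\Delta)\,W(\Psi-\Delta).
\end{equation}

\begin{lemma}\label{lem:contract}
For every $\Phi'\in\mathfrak F$, we have $\sum_{\Phi\ne0:\,\Phi^\flat=\Phi'}W(\Phi)\le W(\Phi')$.
\end{lemma}

\begin{proof}
Fix the direction, say $e_1$, and $I=\{a+1,\dots,a+p\}$. There are $K^C$ choices. Fix also $G=G(I)$ and the total size $h$ of the removed small contours. We count the possible $\Phi$.

Let $Y$ consist of the sites of $\supp\Phi$ in layers $a,\dots,a+p$, together with those that become sites of removed contours. Then $|Y|\le CG+h$. The other sites of $\supp\Phi$, which we call \emph{kept}, can be read off from $\Phi'$ along with their values.

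Consider a $\rho$-connected component of $Y$. Either it is an entire contour of $\Phi$, or it is within distance $\rho$ of a kept site. In the first case it has at least $m/d$ sites, so its position costs at most $|B|\le2^{m/d}$. In the second case the kept site is within $\rho$ of the layers $a,\dots,a+p$. Otherwise it would be within $\rho$ of a removed contour in $\Phi_I$ as well, because the shift does not increase distances. There are at most $CM(\Phi,I)\le CG$ kept sites near these layers.

Thus $Y$ and the values on it can be specified by choosing a set of roots and growing connected sets from them, in at most $C^{G+h}$ ways. By \eqref{eq:gain} and \eqref{eq:drop}, the sum is at most
\[
W(\Phi')\,K^C\sum_{G\ge c\sqrt K}\ \sum_{h\ge0}C^{G+h}e^{-\beta(G+h)/2}\le W(\Phi').\qedhere
\]
\end{proof}

\subsection{The path and its congestion}

We now pass from $\Phi$ to $\Phi^\flat$ by the moves of Lemma~\ref{lem:step}, and call this passage a \emph{stage}. Delete the layers of $I$ one at a time, lowest first. Then remove the small contours one at a time.

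A single deletion turns the current potential $\varphi$ into $\varphi'$, where $\varphi'(y)=\varphi(y+e_1)$ for $y_1>a$ and $\varphi'(y)=\varphi(y)$ otherwise. To carry it out, tile $\Z^d$ by cubes of side $\ell:=\lceil K^{1/(d+1)}\rceil$. By averaging, we can choose the offset so that the union $\Sigma_0$ of their faces satisfies $M(\nabla\varphi,\Sigma_0)\le CK/\ell$. Replace $\varphi$ by $\varphi'$ site by site, finishing each cube before starting the next.

\begin{lemma}\label{lem:stage}
Every state $\Psi$ visited in a stage has at most $Cm$ small contours. The total weight of the $\Phi$ whose stage visits $\Psi$ is at most $e^{C\beta m\log K}W(\Psi)$.
\end{lemma}

\begin{proof}
First let $\Psi=\nabla\psi$ occur during a deletion, so that $\psi=\varphi'$ on a set $U$ and $\psi=\varphi$ off $U$. Let $\Sigma$ be the union of $\Sigma_0$, the current cube, and layer $a+1$. Then $\Psi$ is obtained from $\nabla\varphi$ by surgery along $\Sigma$, and
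\[
M(\nabla\varphi,\Sigma)\le C\big(K/\ell+\ell^d+M(\Phi,I)\big)\le Cm .
\]
Likewise, $\nabla\varphi$ is obtained from $\Phi$ by surgery along part of $I$. Each surgery changes the size by at most $Cm$, so \eqref{eq:surgery} gives $W(\Phi)\le e^{C\beta m}W(\Psi)$. For all but $Cm$ sites of $\supp\Psi$, the $\rho$-neighborhood is a translate of the corresponding one in $\Phi$. A contour containing none of these exceptional sites is a translate of a contour of $\Phi$, and hence is large.

To recover $\Phi$ from $\Psi$, first specify the direction, $I$, the number of completed deletions, the offset, and the current site. There are $K^C$ choices, and they determine $U$. If $y\notin U$ or $y_1\le a$, then $\varphi(y)=\psi(y)$. If $y,y-e_1\in U$ and $y_1>a+1$, then $\varphi(y)=\psi(y-e_1)$. In the remaining cases, $\varphi(y-e_1)=\psi(y-e_1)$ and the edge from $y-e_1$ to $y$ is within distance $1$ of $\Sigma$. At most $Cm$ such edges are nonzero, so listing them recovers $\varphi$ at a cost of $K^{Cm}$. Listing the at most $2m$ nonzero edges touching $I$ then recovers $\Phi$.

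Now let $\Psi$ occur while small contours are being removed. By the above, $\Phi_I$ has at most $Cm$ of them. If $\Delta$ has been removed so far, then $W(\Phi)\le w(\Delta)W(\Psi)$ by \eqref{eq:gain} and \eqref{eq:drop}. The sum of $w(\Delta)$ over families of at most $Cm$ contours in $B$ is at most $K^{Cm}$. Given $\Psi+\Delta=\Phi_I$, there are at most $K^{Cm}$ choices of $\Phi$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal} in Case B]
Join each $\Phi\in\mathfrak F$ to $0$ by iterating stages. The size decreases in every stage, so there are at most $K$ stages and $K^C$ moves. By Lemma~\ref{lem:contract}, the paths whose $k$th stage starts at a given $\Phi'$ have total weight at most $W(\Phi')$. Cauchy--Schwarz and Lemmas~\ref{lem:step} and~\ref{lem:stage} therefore give
\[
\sum_{\Phi\in\mathfrak F}W(\Phi)\,\nu_\Phi\big[(f-F(0))^2\big]
=\sum_{\Phi\in\mathfrak F}W(\Phi)\Big(\Var_{\nu_\Phi}(f)+(F(\Phi)-F(0))^2\Big)
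\le e^{C\beta m\log K}\sum_\Psi W(\Psi)\nu_\Psi[\mathfrak g],
\]
where $\Psi$ runs over the visited states. A given $\omega$ contributes to the last sum only when $\Psi$ consists of all its large inner contours and at most $Cm$ of its small ones. There are at most $K^{Cm}$ such $\Psi$. Averaging over the outer contours and using \eqref{eq:g} completes the proof.
\end{proof}

\section{Healing a local perturbation}\label{sec:heal}

In this section we expand the initial law around $\pi$, and show that each term with few sites decays quickly. Norms are taken with respect to $\pi$.

\begin{lemma}\label{lem:expand}
The density of the point mass at $\nabla X_0$ with respect to $\pi$ is $1+\sum_{\varnothing\ne Z\subseteq\T}g_Z$, where $g_Z$ depends on $X_0$ only through its values on $Z$, and the following hold.
\begin{enumerate}
\item[(a)] $g_Z$ depends on $\omega$ only in $N(Z,2\rho)$, has mean zero, and satisfies $\|g_Z\|_\infty\le e^{C\beta|Z|}$.
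\item[(b)] $g_{Z\cup Z'}=g_Zg_{Z'}$ if $\dist(Z,Z')>L_0$.
\item[(c)] The conditional expectation of $|g_Z|$ given $\omega$ off $N(Z,2\rho)$ is at most a number $\bar g_Z$ that depends only on $X_0$ in $Z$ and satisfies $\E\bar g_Z\le e^{-\lambda|Z|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf D_\gamma$ be the Markov kernel that deletes $\gamma$ if it is present, and let $\mathsf K_x$ add $X_0(x)\nabla\one_x$. The kernels $\mathsf D_\gamma$ commute with each other, and the point mass at $\nabla X_0$ is
\[
\pi\prod_\gamma\mathsf D_\gamma\prod_x\mathsf K_x=\sum_{\Gamma,S}\pi\prod_{\gamma\in\Gamma}(\mathsf D_\gamma-\mathrm{Id})\prod_{x\in S}(\mathsf K_x-\mathrm{Id}).
\]
Let $\mathsf M_Z$ be the sum of the signed kernels on the right over all $(\Gamma,S)$ with $S\cup\bigcup_{\gamma\in\Gamma}\supp\gamma=Z$. Define
\[
g_Z(\omega'):=\sum_\omega\frac{\pi(\omega)}{\pi(\omega')}\,\mathsf M_Z(\omega,\omega').
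\]
The kernel $\mathsf M_Z$ reads $\omega$ only in $N(Z,\rho)$ and changes it only in $N(Z,1)$. Its rows sum to zero, and their absolute sums are at most $C^{|Z|}$. It also factors over sets more than $L_0$ apart. Since the ratio of weights is local, (a) and (b) follow.

The term $(\Gamma,S)$ vanishes unless all contours of $\Gamma$ are present and $X_0\ne0$ on $S$. Deleting $\Gamma$ changes only sites of $Z$. So, even given the configuration off $N(Z,2\rho)$, the term has total variation norm at most $2^{|\Gamma|+|S|}w(\Gamma)\one\{X_0\ne0\text{ on }S\}$. Let $\bar g_Z$ be the sum of these bounds. Every site of $Z$ lies in $S$ or in a contour, so
\[
\E\bar g_Z\le\big(Ce^{-5\lambda/4}+Ce^{-\beta/4}\big)^{|Z|}\le e^{-\lambda|Z|}.\qedhere
\]
\end{proof}

Given the clock rings, a density evolves by applying $E_x$ at each ring at $x$. Write $g(t)$ for the resulting random function. Both $\|g(t)\|_1$ and $\|g(t)\|_\infty$ are nonincreasing in $t$.

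\begin{lemma}\label{lem:heal}
Let $1\le|Z|\le k$ and $n\ge Ck^2$. For every $X_0$, averaging over the clocks,
\[
\E\|g_Z(t(k))\|_1\le e^{-2\lambda k}.
\]
\end{lemma}

\begin{proof}
Let $c_*$ be a small constant. Suppose first that $\lambda k\ge c_*\beta$, which always holds in the setting of Theorem~\ref{thm:perturbed}. A ring at $x$ decreases $\|g\|_2^2$ by $\pi[\Var_xg]$, so
\[
\frac{d}{dt}\E\|g_Z(t)\|_2^2=-\E\,\cE(g_Z(t)).
\]
By \eqref{eq:speed}, the expected number of sites on which $g_Z(t)$ depends is at most $Ck(1+t)^d$. Apply Theorem~\ref{thm:WP} with $K=C_3k$, for a large constant $C_3$. At time $t=\beta KT(K)$, it gives
\[
\E\|g_Z(t)\|_2^2\le\big(e^{-\beta K}+Ck(1+t)^de^{-\beta K/4}\big)e^{C\beta k}\le e^{-\beta k}\le e^{-4\lambda k}.
\]
Here we used that $(1+t)^d\le e^{\beta K/16}$ for $\beta$ large and $\delta$ small. Since $\beta\le\lambda k/c_*$, we have $t\le t(k)$ if $C_1$ is large.

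Now suppose that $\lambda k<c_*\beta$, so that $V=0$. We compare with the zero-temperature dynamics. The terms of $\pi\mathsf M_Z$ with $\Gamma\ne\varnothing$ have total norm at most $C^ke^{-\beta/2}$. The remaining term is a signed sum of the $2^{|Z|}$ measures $\pi\prod_{x\in S}\mathsf K_x$, $S\subseteq Z$, with coefficients $\pm1$ adding to zero. So it suffices to couple each of these with a stationary chain $\omega_t$, using the same clocks. Write the perturbed chain as $\omega_t+\nabla\psi_t$, where $\psi_0$ is supported on $S$.

Starting from the points of $S$, repeatedly replace two boxes at graph distance at most $2$ by their bounding box. This ends with at most $k$ boxes of side at most $Ck$. Every site outside them has at most one neighbor inside. Run both chains for time $t=C\lambda k^{d+1}\le t(k)$, with identical updates away from the boxes and their neighbors. Except with probability $Ck^C(1+t)e^{-\beta/2}$, the following hold up to time $t$:
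\begin{itemize}
\item $\omega$ vanishes within distance $\rho$ of the boxes, by stationarity and Lemma~\ref{lem:gas}(a);
\item every update of the perturbed chain in or next to the boxes chooses a color of minimal energy.
\end{itemize}
On this event $\psi$ stays supported in the boxes and follows the zero-temperature Potts dynamics. An updated site with more than $d$ zero neighbors becomes zero. One with exactly $d$ becomes zero with probability at least $1/2$. Hence $\supp\psi$ is dominated by the set of minus spins in the zero-temperature Ising dynamics started from the boxes.

By \cite[Theorem 1.3]{FSS}, a minus cube of side $L$ surrounded by plus spins disappears within time $CL^d$ with probability at least $1/2$. Repeating this attempt $C\lambda k$ times, $\psi_t=0$ except with probability $ke^{-4\lambda k}$. Altogether,
\[
\E\|g_Z(t)\|_1\le C^k\big(\lambda e^{-\beta/2}+e^{-4\lambda k}\big)\le e^{-2\lambda k},
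\]
provided $c_*$ is small and $\lambda$ is large.
\end{proof}

\section{Lifting the equilibrium estimate}\label{sec:lift}

We prove Theorem~\ref{thm:lift} by estimating each $g_Z$ separately. A part of $Z$ that is far from the rest has time to heal before it interacts, and the resulting gain pays for the choice of its position. To multiply these gains we use a decoupling inequality.

\begin{lemma}\label{lem:decouple}
Let $D_i\subseteq\T$ and $r_i\ge C$ be such that the sets $N(D_i,r_i)$ are disjoint and $|D_i|\le e^{r_i/4}$. If $h_i\ge0$ depends only on $\omega$ in $D_i$, then
\[
\pi\Big[\prod_ih_i\Big]\le\prod_i\Big(2\pi[h_i]+2e^{-c\beta r_i}\|h_i\|_\infty\Big).
\]
\end{lemma}

\begin{proof}
Call a contour \emph{long for $i$} if it meets $D_i$ and has size greater than $r_i/(10\rho)$. A contour meeting two of the sets is long for both. Let $\Gamma$ be the family of all long contours of $\omega$, and let $\mathcal I$ be the set of indices for which one is present. For $i\notin\mathcal I$, let $\Gamma_i$ be the family of contours meeting $D_i$. It determines $h_i$ and is unaffected by deleting $\Gamma$. So the probability of given $\Gamma$ and $(\Gamma_i)_{i\notin\mathcal I}$ is at most $w(\Gamma)$ times the probability of the given $(\Gamma_i)_{i\notin\mathcal I}$.

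A long contour has size at least $c\sum r_i$, summed over the sets that it meets. Using half of its weight for this bound and summing with the other half, the total of $w(\Gamma)$ over families with given $\mathcal I$ is at most $\prod_{i\in\mathcal I}2e^{-c\beta r_i}$.

The probability of the given families $\Gamma_i$ is $\prod_iw(\Gamma_i)$ times a ratio of partition functions. By Lemma~\ref{lem:gas}(c), its logarithm differs from the sum of the logarithms of the marginal probabilities only through clusters that meet $N(D_i,r_i/4)$ for two different indices. These contribute at most $\sum_iCr_i^d|D_i|e^{-r_i/2}\le\sum_i\log2$. So the joint probability is at most the product of twice the marginals. Summing over $\mathcal I$ proves the lemma.
\end{proof}

A \emph{$j$-component} of $Z$ is a maximal subset connected by steps of length at most $L_j$. We define its \emph{order} recursively. For a $0$-component $Y$, put $\kappa_0(Y):=|Y|$. For a $j$-component $Y$ with $(j-1)$-components $Y_1,\dots,Y_p$, put
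\[
\kappa_j(Y):=\max\Big\{k_j,\ \sum_{i=1}^p\kappa_{j-1}(Y_i)\Big\}.
\]
We say that $Y$ is \emph{healed at level $j$} if the sum is less than $k_j$. Always $\kappa_j(Y)\ge|Y|$, and a component healed at level $j$ has fewer than $k_j$ sites.

\begin{lemma}\label{lem:term}
For nonempty $Z$, averaging over the clocks and $X_0$,
\[
\E\|g_Z(t_J)\|_1\le\prod_{Y\text{ a $J$-component of }Z}e^{-\lambda\kappa_J(Y)}.
\]
\end{lemma}

\begin{proof}
Among the components healed at some level $j\le J$, select those that are not contained in a component healed at a higher level $j'\le J$. They are disjoint. Call the $0$-components outside them \emph{leftover}. By the recursion, the sum of $\kappa_J$ over the $J$-components equals the sum of $k_j$ over the selected components plus the total number of leftover sites. By Lemma~\ref{lem:expand}(b), $g_Z$ is the product of the $g_Y$ over the selected and leftover components.

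Let $Y$ be selected at level $j$, and write $L=L_j$ and $k=k_j$. The rest of $Z$ is at distance greater than $L$ from $Y$. Call $Y$ \emph{spoiled} if some chain in $N(Y,L/4)$ has displacement at least $L/40$ by time $t_j$. By \eqref{eq:speed} and the choice of $C_1$ and $C_2$, this has probability at most $e^{-2\lambda k}$.

If $Y$ is not spoiled, let $\mathcal U_Y$ consist of the rings in $N(Y,L/20)$ up to time $t_j$, together with all rings from which a chain leads to one of them. These rings lie in $N(Y,L/10)$. Any earlier ring within distance $\rho$ of a ring of $\mathcal U_Y$ also belongs to $\mathcal U_Y$. The operators $E_x$ and $E_y$ commute when $\dist(x,y)>\rho$, so we may perform the updates of all the sets $\mathcal U_Y$ first.

The updates in $\mathcal U_Y$ act only on the factor $g_Y$. They turn it into $g_Y(t_j)$, since the other rings up to time $t_j$ do not touch the sites on which it depends. The remaining updates are contractions in $L^1$. Put $h_Y:=|g_Y(t_j)|$ if $Y$ is not spoiled, and $h_Y:=|g_Y|$ otherwise. Then
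\[
\|g_Z(t_J)\|_1\le\pi\Big[\prod_{Y\text{ selected}}h_Y\prod_{Y\text{ leftover}}|g_Y|\Big]
\le\pi\Big[\prod_{Y\text{ selected}}h_Y\Big]\prod_{Y\text{ leftover}}\bar g_Y,
\]
where we integrated out the leftover factors one at a time using Lemma~\ref{lem:expand}(c).

The factors on the right depend on the clocks and on $X_0$ in disjoint regions. Averaging therefore replaces each $\bar g_Y$ by at most $e^{-\lambda|Y|}$, and each $h_Y$ by its average $\bar h_Y$. The function $\bar h_Y$ depends only on $\omega$ in $N(Y,L/10)$. By Lemmas~\ref{lem:expand} and~\ref{lem:heal}, it satisfies
\[
\|\bar h_Y\|_\infty\le e^{C\beta k},\qquad \pi[\bar h_Y]\le2e^{-2\lambda k}.
\]
Apply Lemma~\ref{lem:decouple} with $D=N(Y,L/10)$ and $r=L/10$. Since $L$ is at least a large multiple of $k$, each selected component contributes at most $4e^{-2\lambda k}+2e^{-c\beta L+C\beta k}\le e^{-\lambda k}$.
\end{proof}

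\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $\sum^{(j)}$ denote the sum over sets $Y\ni0$ that are connected by steps of length at most $L_j$. Choose a constant $\lambda_0$ with $\sum^{(0)}e^{-\lambda_0|Y|}\le1$. Put $N_j:=(2L_j+1)^d$ and
\[
\lambda_j:=\lambda_{j-1}+\frac{1+\log(k_{j-1}N_j)}{k_{j-1}} .
\]
By \eqref{eq:summable}, $\lambda_j\le\lambda/2$ for all $j$, provided $\lambda\ge4\lambda_0$. We claim that
\begin{equation}\label{eq:induction}
\sum\nolimits^{(j)}e^{-\lambda_j\kappa_j(Y)}\le1 .
\end{equation}

Assume this for $j-1$. Give a $(j-1)$-component $Y$ the weight $v(Y):=e^{-\lambda_j\kappa_{j-1}(Y)}$. Since $\kappa_{j-1}(Y)\ge\max\{|Y|,k_{j-1}\}$,
\begin{equation}\label{eq:tree}
\sum\nolimits^{(j-1)}v(Y)e^{|Y|/k_{j-1}}\le e^{1-(\lambda_j-\lambda_{j-1})k_{j-1}}=\frac1{k_{j-1}N_j}.
\end{equation}
The term of a set in \eqref{eq:induction} is at most the product of the weights of its $(j-1)$-components. These components form a tree rooted at the one containing $0$, in which each child has a site within distance $L_j$ of its parent.

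Let $y_p$ be the total weight of such trees of depth at most $p$, with $y_{-1}=0$. A parent $Y$ has at most $N_j|Y|$ sites at which a child can be attached, so
\[
y_{p}\le\sum\nolimits^{(j-1)}v(Y)e^{N_j|Y|y_{p-1}}.
\]
By \eqref{eq:tree} and induction on $p$, we get $y_p\le1/(k_{j-1}N_j)\le1$. This proves \eqref{eq:induction}.

Since $\kappa_J\ge k_J$, it follows that $\sum^{(J)}e^{-\lambda\kappa_J(Y)}\le e^{-\lambda k_J/2}$. A set $Z$ is determined by its $J$-components. Lemmas~\ref{lem:expand} and~\ref{lem:term} therefore give
\[
\E\big\|\P_{X_0}(\nabla X_{t_J}\in\cdot\,)-\pi\big\|_{\TV}\le\sum_{Z\ne\varnothing}\E\|g_Z(t_J)\|_1\le\exp\big(n^de^{-\lambda k_J/2}\big)-1 .
\]
The distance to $\pi$ is nonincreasing in time, which completes the proof.
\end{proof}

\end{document}
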